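# Bow Shocks of Weak Type Ahead of a Prescribed Convex Wedge for Two-Dimensional Steady Compressible Euler Flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a detached shock ahead of a given convex blunt wedge for the full steady Euler system. The flow behind it is subsonic and tends to the weak oblique shock state at infinity. The result holds for every supersonic Mach number, every adiabatic exponent, and every wedge angle between the sonic and the detachment angle. The nose may have any convex shape, but the profile must turn slowly once its inclination comes close to the detachment angle. We also show that some restriction of this kind is necessary. The shock polar is used as a boundary condition for the elliptic system of the flow angle and the pressure, which gives a priori estimates without a background solution. The stand-off distance is then found from a scalar solvability condition.

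## 1. Introduction and main results

This paper concerns the shock that stands ahead of a blunt wedge in a uniform supersonic stream. Far from the nose it may approach either of the two oblique shocks that the wedge angle permits, and the weak one is what is commonly observed. Bae–Xiang [2] constructed bow shocks of strong type for irrotational flow at large Mach numbers, and discussed the full Euler system as an open problem in [3]. Recently, Elling [9] obtained the first bow shocks of weak type. His flows are irrotational and are built in the hodograph plane, so the body is an outcome of the construction.

It is natural to ask whether a bow shock of weak type exists ahead of a body given in advance, and whether it exists when the entropy and vorticity produced by the curved front are kept. We answer both questions affirmatively under a condition on the curvature of the body.

### 1.1. The bow shock problem

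The flow of a polytropic gas with exponent $\gamma>1$ is governed by
$$
\operatorname{div}(\rho\mathbf u)=0,\qquad \operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla p=0,\qquad \operatorname{div}(\rho\mathbf uB)=0, \tag{1.1}
$$
where $\mathbf u=(u,v)=q(\cos\theta,\sin\theta)$ and $B=\frac12q^2+\frac{\gamma p}{(\gamma-1)\rho}$. We write $z=(x,y)$, $U=(\rho,u,v,p)$ and $M=q/\sqrt{\gamma p/\rho}$. The incoming state $U_-=(\rho_-,q_-,0,p_-)$ is constant, with $M_->1$. On a shock front $x=f(y)$ we require $p>p_-$ and the Rankine–Hugoniot conditions
$$
[\rho u]=f'[\rho v],\quad [\rho u^2+p]=f'[\rho uv],\quad [\rho uv]=f'[\rho v^2+p],\quad [B]=0. \tag{1.2}
$$

**Remark 1.1.** We recall the shock polar; see [8] and [11, §2.1]. The states behind the front are parametrized by $p\in(p_-,p_N]$, where $p_N$ is the normal shock pressure. They satisfy $\theta=\pm\vartheta_0(p)$, where
$$
\tan\vartheta_0(p)=\frac{p-p_-}{\gamma M_-^2p_--(p-p_-)}\sqrt{\frac{p_N-p}{p+\frac{\gamma-1}{\gamma+1}p_-}}\,. \tag{1.3}
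$$
The two halves form a smooth curve, along which $f'$ and the entropy vary smoothly. On the half $\theta\ge0$ we have $f'\geq0$. As $p$ grows, $f'$ strictly decreases and the entropy strictly increases.

The function $\vartheta_0$ increases strictly to the detachment angle $\theta_*=\vartheta_0(p_*)<\pi/2$, and then decreases strictly to $0$. The state is subsonic exactly when $p>p_s$, where $p_s<p_*$. Put $\theta_s=\vartheta_0(p_s)$.

Fix $\theta_w\in(\theta_s,\theta_*)$, and define $p_w\in(p_s,p_*)$ by $\vartheta_0(p_w)=\theta_w$. Then $(\theta_w,p_w)$ is the weak oblique shock. These are all the angles for which the weak shock is subsonic and differs from the strong one.

The body $\mathcal B$ is convex and symmetric about the $x$-axis, with tip at the origin $O$. Its upper boundary, the *profile*, is of class $C^2$ away from $O$ and has curvature $\kappa\ge0$. Its inclination $\Theta$ is nonincreasing, is at most $\pi/2$ at $O$, and tends to $\theta_w$ at infinity. The body is blunt when $\Theta(O)=\pi/2$.

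**Bow shock problem ⟦BSP⟧.** Find an even $f\in C^2(\mathbb R)$ with $\mathcal B\subset\{x>f(y)\}$, and a symmetric flow $U$ in $\mathcal D_+=\{x>f(y)\}\setminus\mathcal B$, continuous on $\overline{\mathcal D_+}$ and $C^1$ off $\partial\mathcal B$, such that:

1. (1.1) holds in $\mathcal D_+$, and $\mathbf u$ is tangent to $\partial\mathcal B$.
2. (1.2) and $p>p_-$ hold on the front.
3. $M<1$ in $\overline{\mathcal D_+}$, the speed vanishes exactly at $O$, and $u,v\ge0$ for $y\ge0$.
4. $(\theta,p)\to(\theta_w,p_w)$ as $|z|\to\infty$ with $y\ge0$.

The stand-off distance $d=-f(0)$ is one of the unknowns.

### 1.2. Existence of bow shocks of weak type

**Theorem 1.2.** *Let $\gamma>1$, $M_->1$, $\theta_w\in(\theta_s,\theta_*)$, $\theta_1\in(\theta_*,\pi/2)$ and $K>0$. There is $\epsilon>0$, depending only on $\gamma,U_-,\theta_w,\theta_1,K$, with the following property. Suppose that $\Theta(O)\ge\theta_1$ and*
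$$
|z|\kappa(z)\le K\ \text{ on the profile},\qquad |z|\kappa(z)\le\epsilon\ \text{ wherever }\Theta(z)\le\theta_1. \tag{1.4}
$$
*Then ⟦BSP⟧ has a solution. It satisfies $\sup M<1$ and is $C^\infty$ off $\partial\mathcal B$, up to the front. The front is smooth and strictly convex. Moreover,*
$$
C^{-1}r_2\le d\le Cr_*, \tag{1.5}
$$
*where $r_2$ and $r_*$ are the distances from $O$ to the first points of the profile with inclinations $\frac12(\theta_1+\theta_*)$ and $\theta_*$, and $C$ depends only on $\gamma,U_-,\theta_w,\theta_1$.*

Elling points out in [9] that supersonic regions must be expected for general convex bodies. The next theorem confirms that the curvature condition cannot simply be dropped.

**Theorem 1.3.** *There are $c,C>0$, depending only on $\gamma,U_-,\theta_w$, with the following property. If ⟦BSP⟧ has a solution, then any points $z,z'$ of the profile with $z'$ downstream of $z\neq O$ and $\Theta(z')<\theta_*$ satisfy*
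$$
\big(\Theta(z)-\Theta(z')\big)^2\log\frac{c|z|}{|z-z'|}\le C. \tag{1.6}
$$
*In particular, there is no solution if the profile has a sufficiently sharp shoulder ending below the detachment angle.*

**Remark 1.4.** Condition (1.4) is scale invariant and contains no smallness of the nose. Any convex $C^2$ arc from $O$ with inclination above $\theta_1$, a circular arc for instance, can be continued to a profile satisfying (1.4). Indeed, a curvature $\epsilon/s$, with $s$ the arc length, produces any desired total turning. An explicit example is $\Theta=\theta_w+(\frac\pi2-\theta_w)(1+s)^{-\nu}$ with small $\nu>0$.

Each streamline keeps its own entropy, so the density and the speed have no single limit at infinity. This is why condition 4 involves only $\theta$ and $p$. We do not prove uniqueness, and we do not close the gap between (1.4) and (1.6).

Our starting point is the idea of Fang–Gao–Xiang [10], which builds on Fang–Liu–Yuan [11]. The shock polar is a boundary condition for the elliptic system of $(\theta,p)$, and it controls the subsonic flow without any closeness to a background state. The position of the shock is then fixed by a solvability condition, as in Fang–Xin [12].

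The first difficulty is that the estimates of [10] require $p>p_*$ on the front, whereas a bow shock of weak type must pass through $p_*$. We write the polar as a graph over a sheared pressure and let the boundary state slide along it. A winding number count shows that the resulting map to the $(\theta,p)$-plane is injective. The area of its image then bounds the energy.

The second difficulty is that $d$ is unknown and the flow stagnates at $O$. We replace the stagnation point by a streamline of constant pressure, a device going back to Chaplygin. We then vary $d$ until the state at infinity is the weak one.

Attached transonic shocks on wedges have been studied by perturbation, for instance in [5, 7], and their global uniqueness in [11]. Apart from [2, 9], detached shocks were constructed in [6], for potential flow in a bounded region ahead of a sharp wedge. We know of no earlier bow shock of weak type for the full Euler system, or for a prescribed body in any model. Lemma 3.1(c) below is a rotational counterpart of Elling's univalence theorem [9, Theorem 1]. Hodograph and quasiconformal arguments in gas dynamics are classical [4, 14, 19]. The role of the point of inclination $\theta_*$ in (1.5) agrees with Moeckel's approximate theory [17].

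### 1.3. Outline of the paper

Section 2 introduces a relaxed problem in Lagrangian coordinates. Section 3 contains the a priori estimates. Theorem 1.2 is proved in Section 4, and Theorem 1.3 in Section 5.

## 2. Reformulation and a relaxed problem

We work in $y\ge0$. Constants $c,C$ depend only on $\gamma,U_-,\theta_w,\theta_1$ unless more is indicated. A matrix field is called *uniformly elliptic* if it is bounded and its symmetric part is uniformly positive. Let $J$ be the counterclockwise rotation by $\pi/2$. Adding a bounded multiple of $J$ preserves uniform ellipticity.

### 2.1. The equations behind the shock front

Here $B$ equals its upstream value. Let $\Pi$ be the stagnation pressure, which is a decreasing function of the entropy, and put $t=p/\Pi$. Then
$$
q^2=2B\big(1-t^{1-1/\gamma}\big),\qquad \rho=\Pi\hat\rho,\qquad \hat\rho=\frac{\gamma t^{1/\gamma}}{(\gamma-1)B},\qquad m:=\hat\rho q. \tag{2.1}
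$$
Thus $q,\hat\rho,m,M$ depend on $t$ alone. The state is subsonic exactly when $t>t_s:=(\frac2{\gamma+1})^{\gamma/(\gamma-1)}$. On $(t_s,1]$ the function $m$ decreases to $0$, and $t$ is a smooth function of $m^2$.

Put $\mathbf e=(\cos\theta,\sin\theta)$ and $\mathbf n=J\mathbf e$. Where $q>0$, system (1.1) is equivalent to
$$
\partial_{\mathbf e}\Pi=0,\qquad -\partial_{\mathbf n}p=\rho q^2\,\partial_{\mathbf e}\theta,\qquad \partial_{\mathbf e}p=\frac{\rho q^2}{1-M^2}\,\partial_{\mathbf n}\theta. \tag{2.2}
$$
The last equation is conservation of mass, $\partial_{\mathbf e}\log m+\partial_{\mathbf n}\theta=0$.

Following Munk–Prim [18], define the stream function by $\nabla\Psi=m\mathbf n$, with $\Psi=0$ on the axis, and write $\Pi=e^{h(\Psi)}$. Crocco's relation reads $\operatorname{div}(\nabla\Psi/\hat\rho)=t\,h'(\Psi)$, that is,
$$
\mathcal L\Psi:=\Big(\mathbf e\otimes\mathbf e+\frac{\mathbf n\otimes\mathbf n}{1-M^2}\Big):D^2\Psi=\hat\rho\,t\,h'(\Psi). \tag{2.3}
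$$
The coefficients are smooth functions of $\nabla\Psi$, also at $\nabla\Psi=0$.

Let $\Pi_N<\Pi_w$ be the stagnation pressures behind the normal and the weak shock. Fix $p_1<p_w$ with $p_1/\Pi_w>t_s$, and put $p_2=\frac12(p_N+\Pi_N)$. Fix $k>0$ so small that
$$
k\vartheta_0'\le\tfrac12\ \text{ on }[p_w,p_N),\qquad k\pi/2<p_2-p_N,
$$
and introduce the sheared pressure
$$
P=p-k\theta,\qquad P_w=p_w-k\theta_w,\qquad P_*=p_*-k\theta_*.
$$

Along the polar arc $p_w\le p\le p_N$, $\theta\ge0$, we have $dP/dp\ge\frac12$ and $|d\theta/dP|\le1/k$. So this arc is a Lipschitz graph $\theta=\vartheta(P)$ over $[P_w,p_N]$. On it, the slope $f'=F(P)$ and the stagnation pressure $\Pi=\hat\Pi(P)$ are continuous and strictly decreasing.

Extend $\vartheta,F,\hat\Pi$ continuously to $\mathbb R$ by constants. Thus $\vartheta=\theta_w$ for $P\le P_w$, and $\vartheta=0$ for $P\ge p_N$. Every superlevel set of $\vartheta$ is an interval.

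### 2.2. Lagrangian coordinates

Put $\xi=x+y$ and $\eta=\Psi$. Write the front as $\xi=g(\eta)$, and put $a=\xi-g(\eta)$. The subsonic region becomes the quadrant $Q=\{a>0,\ \eta>0\}$.

We call the side $a=0$ the *shock*, the side $\eta=0$ the *wall*, and the corner the *foot*. Wall points are labelled by $\xi=a-d$, and the part $\xi\le0$ is the *axis*. We identify $\overline Q\cup\{\infty\}$ conformally with the closed unit disc.

The trace of $P$ on the shock determines
$$
\Pi(\eta)=\hat\Pi(P(0,\eta)),\qquad g'(\eta)=\frac{\big(1+F(P(0,\eta))\big)\Pi(\eta)}{\rho_-q_-},\qquad g(0)=-d. \tag{2.4}
$$
With $b=\cos\theta+\sin\theta$, we have $(\partial_{\mathbf e},\partial_{\mathbf n})^\top=T(\partial_a,\partial_\eta)^\top$, where
$$
T=\begin{pmatrix}b&0\\ \cos\theta-\sin\theta-g'm&m\end{pmatrix}.
$$
Since $T^\top JT=(\det T)J$, the last two equations of (2.2) become
$$
J\nabla p=\mathcal A\nabla\theta,\qquad \mathcal A=\frac{\rho q^2}{\det T}\,T^\top\operatorname{diag}\Big(1,\frac1{1-M^2}\Big)T. \tag{2.5}
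$$
Equivalently,
$$
J\nabla\theta=-\mathcal C\nabla P,\qquad \mathcal C=J^\top(\mathcal A-kJ)^{-1}J. \tag{2.6}
$$
Where $0\le\theta\le\pi/2$ and $p_1\le p\le p_2$, both $\mathcal A$ and $\mathcal C$ are uniformly elliptic with constants $c,C$.

### 2.3. The relaxed problem

Regard $\Theta$ as a function of $\xi>0$, and put $\theta_2=\frac12(\theta_1+\theta_*)$. Let $\xi_1<\xi_2<\xi_*$ be the infima of the sets where $\Theta$ is at most $\theta_1,\theta_2,\theta_*$, respectively. Here $\xi_1=0$ is allowed. On the profile, $|z|\le\xi\le\sqrt2|z|$. So (1.4) gives
$$
|\xi\Theta'|\le2\epsilon\ \text{ where }\Theta\le\theta_1,\qquad \xi_1/\xi_2\le e^{-(\theta_1-\theta_2)/(2\epsilon)}. \tag{2.7}
$$

Let $d>0$ and $\tau\in[0,1]$. Let $j$ be an integer so large that
$$
\frac{\pi}{2j}<\min(d,\xi_2),\qquad j>\xi_*,\qquad p^\sharp:=\Pi_N-\frac1j>p_2.
$$
On the part $\xi>0$ of the wall put
$$
\Theta^\flat(\xi)=\min\Big\{\Theta(\xi),\ j\xi,\ \frac{\tau\pi}2,\ \Big(\frac\pi2-\epsilon\log\frac\xi j\Big)_+\Big\}, \tag{2.8}
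$$
and put $\Theta^\flat=0$ on the axis and on the shock. This function is Lipschitz and compactly supported. It is first nondecreasing and then nonincreasing. If $\tau=1$, it equals $\Theta$ on $[\pi/(2j),j]$. Finally, put $\ell(P)=(p^\sharp-P)/k$, so that $\theta=\ell(P)$ means $p=p^\sharp$.

**Relaxed problem ⟦RP⟧.** Find $\Phi=(P,\theta)$, continuous on $\overline Q\cup\{\infty\}$ and with finite Dirichlet integral, which satisfies (2.4), (2.6), $P(0,0)=p_N$, and
$$
\theta=G:=\min\big\{\max\big(\Theta^\flat,\vartheta(P)\big),\ \ell(P)\big\}\qquad\text{on }\partial Q. \tag{2.9}
$$
In evaluating $\mathcal A$, we truncate $\theta$ to $[0,\pi/2]$ and $t$ to $[p_1/\Pi_w,\,p^\sharp/\Pi_N]$. Then $\mathcal A$ and $\mathcal C$ are uniformly elliptic, with constants depending on $j$.

Condition (2.9) is the slip condition $\theta=\Theta^\flat$, with two exceptions. A state that would enter the polar slides along it, and a pressure that would exceed $p^\sharp$ stays equal to $p^\sharp$.

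We call a solution *admissible* if
$$
\tau>0,\qquad P(\infty)\ge P_w,\qquad p\ge p_1\ \text{ in }Q.
$$

## 3. A priori estimates behind the shock front

For a solution of ⟦RP⟧ we have $\det D\Phi=\nabla\theta\cdot\mathcal A\nabla\theta$. Hence $\Phi$ is quasiregular, meaning that $|D\Phi|^2$ is bounded by a constant times $\det D\Phi$. So is $(P,\theta-\Lambda(P))$ for any Lipschitz function $\Lambda$.

A planar quasiregular map is a holomorphic function of a quasiconformal homeomorphism [1, §5.5]. We use two consequences.

**(Q1)** A nonconstant quasiregular map is open. If it is continuous on the closed disc, a point off the image of the boundary has at most as many preimages as the winding number of the boundary curve about it.

**(Q2)** Let $(\Phi_1,\Phi_2)$ be nonconstant and quasiregular on an upper half-disc, with finite Dirichlet integral, and continuous up to the diameter. Suppose $\Phi_2\ge0$, with equality on the diameter. Then its reflection is a local homeomorphism along the diameter, and $\Phi_1$ is strictly increasing there.

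For (Q2), note that the reflected map is quasiregular, hence locally equivalent to a power $\zeta^n$. The preimage of the open upper half-plane is exactly the upper half-disc, so $n=1$.

### 3.1. The image in the phase plane

Let $E$ be the arc of the boundary on which $\Theta^\flat=0$. In counterclockwise order it consists of the far part of the wall, the point $\infty$, the shock, and the axis.

**Lemma 3.1.** *An admissible solution has the following properties.*

*(a) $\vartheta(P)\le\theta\le\pi/2$ and $p\le p^\sharp$ everywhere. Hence the truncations in $\mathcal A$ are inactive.*

*(b) On $E$ we have $\theta=\vartheta(P)$, and $P$ is strictly increasing counterclockwise. So $P(0,\eta)$ decreases from $p_N$ to $P(\infty)$, and the shock states lie on the polar. On the axis, $\theta=0$ and $p\ge p_N$.*

*(c) $\Phi$ is injective in $Q$.*

*(d) Suppose that $p<p^\sharp$ at a wall point $\xi_0$, and that $\Theta^\flat$ is nonincreasing on $[\xi_0,\infty)$. Then $\theta=\max(\Theta^\flat,\vartheta(P))$ on $[\xi_0,\infty)$.*

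*(e) If $P(\infty)=P_w$, then $P<P_*$ and $\theta=\max(\Theta^\flat,\theta_w)$ on the wall for $\xi\ge\xi_*$.*

*Proof.* The proof has four steps.

*Step 1.* A constant solution would equal $(p_N,0)$, which violates (2.9) where $\Theta^\flat>0$. So $\Phi$ is open.

Put $\Lambda=\min(\vartheta,\ell)$. Since $\vartheta$ has Lipschitz constant $1/k$, we have $\Lambda=\vartheta$ for $P\le p^\sharp$, and $\Lambda=\ell$ for $P\ge p^\sharp$. On the boundary, $\Lambda(P)\le\theta\le\min(\ell(P),\pi/2)$. By openness these inequalities hold strictly in $Q$. This forces $P<p^\sharp$ in $Q$, and (a) follows.

Now (2.9) gives $\theta=\vartheta(P)$ on $E$. Applying (Q2) to $(P,\theta-\vartheta(P))$ proves (b).

*Step 2.* On the boundary put $\hat\Theta=\min(\Theta^\flat,\ell(P))$, so that $\theta=\max(\hat\Theta,\vartheta(P))$. On an interval where $\hat\Theta<\Theta^\flat$, we have $\theta=\hat\Theta=\ell(P)$. By (Q2) applied to $(-P,\ell(P)-\theta)$, the function $\hat\Theta$ is strictly increasing on such an interval.

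A maximal interval of this kind cannot begin at a point beyond which $\Theta^\flat$ is nonincreasing. In the situation of (d) we have $\hat\Theta=\Theta^\flat$ at $\xi_0$, so (d) follows.

The superlevel sets of $\hat\Theta$ on the wall are intervals. Otherwise $\hat\Theta$ would have, on some interval, an interior minimum below both end values. The superlevel sets of $\Theta^\flat$ are intervals, so $\hat\Theta<\Theta^\flat$ at that minimum. This contradicts the strict monotonicity just proved.

*Step 3.* For all but countably many $\theta_0>0$, the function $\hat\Theta$ either misses $\theta_0$ or crosses it exactly twice, once upward and once downward. Take such a $\theta_0$. Take a point $(P_0,\theta_0)$ with $\theta_0>\vartheta(P_0)$ which is not the image of either crossing.

The set $\{\vartheta\ge\theta_0\}$ is an interval that does not contain $P_0$. So one of the two rays from $(P_0,\theta_0)$ along the line $\theta=\theta_0$ lies in $\{\theta>\vartheta(P)\}$. The boundary curve can meet this ray only at the two crossings, which have opposite directions. Hence its winding number is at most $1$.

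Such points are dense in $\{\theta>\vartheta(P)\}$, which contains $\Phi(Q)$. If two points of $Q$ had the same image, an open set would be covered twice. This proves (c).

*Step 4.* Let $P(\infty)=P_w$. The closed shock lies in the interior of $E$ and is mapped onto the polar arc $P_w\le P\le p_N$. By (Q2), each point of this arc has a neighborhood in $\{\theta>\vartheta(P)\}$ that is covered by points of $Q$ close to its preimage on the shock. By (c), no other boundary point is mapped to the arc.

For $\xi\ge\xi_*$ we have $\theta\le\theta_*$ on the wall. If $P=P_*$ there, then (a) puts the state on the arc, which is impossible. Since $P(\infty)<P_*$, we obtain $P<P_*$. Then $p<p^\sharp$, so $\theta=\max(\Theta^\flat,\vartheta(P))$.

If $P\le P_w$, this is the asserted formula. If $P>P_w$, the state is off the arc, so $\theta=\Theta^\flat>\vartheta(P)>\theta_w$. This proves (e). ∎

**Lemma 3.2.** *Let $\Phi$ be admissible and $\zeta_0\in\overline Q$. Suppose that for each $r\in(r',r'')$ the set $Q\cap\partial B_r(\zeta_0)$ is an arc, and that $p\le p_N$ at one of its endpoints. If $r''/r'\ge C$, then on one of these arcs*
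$$
\operatorname{osc}(\theta,p)\le C\big(\log(r''/r')\big)^{-1/2}.
$$

*Proof.* By injectivity, $\int_Q\nabla\theta\cdot\mathcal A\nabla\theta$ is at most the area of the image, hence at most $\pi\Pi_N/2$. Therefore
$$
\int_{\{p\le p_2\}}\big(|\nabla\theta|^2+|\nabla p|^2\big)\le C.
$$
Let $L(r)$ be the integral of $|\nabla\theta|+|\nabla p|$ over the part of the arc where $p\le p_2$. By Cauchy–Schwarz, $\int L(r)^2\,dr/r\le C$.

Choose $r$ such that $\Phi$ is absolutely continuous on the arc and $L(r)\le C(\log(r''/r'))^{-1/2}$. If this bound is below $p_2-p_N$, the arc cannot leave $\{p<p_2\}$. Then $L(r)$ bounds the oscillation. ∎

**Lemma 3.3.** *There are constants $C_1,C_2\ge1$ such that every admissible solution satisfies*
$$
d\ge\xi_2/C_1\ \text{ if }\tau=1,\qquad d\le C_2\xi_*\ \text{ if }P(\infty)=P_w.
$$

*Proof.* Let $\tau=1$. Consider the quarter circles about the foot with radii in $(2d,\xi_2)$. At the shock endpoint, $\theta\le\theta_*$ and $p\le p_N$. At the wall endpoint, $\theta\ge\theta_2$ or $p=p^\sharp$. So the oscillation is bounded below on each arc, and Lemma 3.2 bounds $\xi_2/d$.

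Let $P(\infty)=P_w$. Consider the semicircles about $(d,0)$ with radii in $(\xi_*,d)$. By Lemma 3.1(b) and (e), $p\ge p_N$ at one endpoint and $p<p_*$ at the other. So Lemma 3.2 bounds $d/\xi_*$. ∎

### 3.2. The flow in the physical plane

**Lemma 3.4.** *An admissible solution defines a smooth solution of (1.1) and (2.3) in the region $\Omega$ between a convex front $x=f(y)$ and a $C^1$ wall of inclination $\theta$. Here $f(0)=-d$, (1.2) holds, and $\Psi\in C^1(\overline\Omega)$ with $|\nabla\Psi|\le C$.*

*The part $\xi\ge0$ of the wall is at distance at least $cd$ from the front. After reflection in the axis, the derivatives of order $n$ of $U$ are bounded by $C_nd^{-n}$ within distance $cd$ of the front. Moreover,*
$$
|f^{(n+1)}|+|h^{(n)}|\le C_nd^{-n},\qquad 0\le h'(\eta)\le Cd^{-2}\eta\quad(\eta\ge0). \tag{3.1}
$$

*Proof.* The proof has three steps.

*Step 1.* In the variables $(\xi,\eta)$ consider the continuous form
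$$
dy=\frac{\sin\theta}b\,d\xi+\frac{d\eta}{mb}.
$$
Since $\Pi$ depends only on $\eta$, the last equation of (2.2) says that this form is closed in the sense of distributions. Integrate it with $y=0$ at the foot, and put $x=\xi-y$.

The sections $\xi=\text{const}$ of the domain are intervals, and $y_\eta>0$. So we obtain a $C^1$ diffeomorphism onto a region $\Omega$. In $\Omega$, (2.2) holds almost everywhere, and $\Psi=\eta$. The wall has inclination $\theta$.

On the shock, the states lie on the polar. The first relation of (1.2) therefore gives $\rho_-q_-=\Pi m(\cos\theta-F\sin\theta)$. Together with (2.4), this yields
$$
\frac{dy}{d\eta}=\frac{\Pi}{\rho_-q_-},\qquad \frac{dx}{dy}=F.
$$
Hence all of (1.2) holds. By Lemma 3.1(b), $f$ is convex, $0\le f'\le C$, and $h$ is increasing.

*Step 2.* Extend $\Psi$ by zero below the wall. It is then Lipschitz on the convex set $\{x\ge f(y),\ y\ge0\}$. So $(a,\eta)$ is a Lipschitz function of $z$ on $\Omega$, with constant $C$.

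On the front, $\Psi\ge cy$. Hence a point of the front at height $y$ is at distance at least $cy$ from the wall. Points of the front with $y\le cd$ have $\xi\le-d/2$. These two facts give the distance bound.

Rescale so that $d=1$. Apply Lemma 3.2 to circles about a point $\zeta_0$ of the shock, with radii in $(r,1)$. The selected arc cuts off a region whose remaining boundary lies in $E$, where $P$ is monotone and $\theta=\vartheta(P)$. By openness, for small $r$,
$$
\operatorname{osc}_{Q\cap B_r(\zeta_0)}\Phi\le C|\log r|^{-1/2}.
$$
So $(\theta,p)$ has a uniform modulus of continuity at the front, also in the physical plane.

*Step 3.* Reflect the flow in the axis, with $\theta,\Psi$ odd and $p,\Pi,f,h$ even. In a disc of small fixed radius about any point of the front, the state stays near one point of the polar. There the polar is a smooth graph $p=\phi(\theta)$ or $\theta=\phi(p)$. Put
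$$
(w,\tilde w)=(p-\phi(\theta),\,\theta)\qquad\text{or}\qquad(w,\tilde w)=(\theta-\phi(p),\,-p),
$$
respectively. By (2.2), $J\nabla w=\mathcal M\nabla\tilde w$, where $\mathcal M$ is a smooth, uniformly elliptic function of $(\theta,p,\Pi)$. Thus
$$
\operatorname{div}\big(J^\top\mathcal M^{-1}J\nabla w\big)=0,\qquad w=0\ \text{ on the front}.
$$

The front is Lipschitz, so $w$ has a uniform Hölder bound [13, Theorem 8.29]. Caccioppoli's inequality gives $\int_{B_r}|\nabla w|^2\le Cr^{2\alpha}$. The same bound holds for $\nabla\tilde w$, so $\tilde w\in C^\alpha$ by Morrey's lemma.

Suppose that $(\theta,p)$ is bounded in $C^{n,\alpha}$ near the whole front. The relations of Step 1 then bound $f'$ and $h$ in $C^{n,\alpha}$. The identity $\nabla\Psi=m(pe^{-h(\Psi)})\,\mathbf n$ does the same for $\nabla\Psi$, and hence for $\mathcal M$. Schauder's estimate now bounds $w$ in $C^{n+1,\alpha}$, and the first order system bounds $\tilde w$. Induction gives all the derivative bounds.

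Since $h$ is even, $h'(0)=0$, and (3.1) follows. With $h$ smooth, (2.3) holds almost everywhere, and elliptic regularity makes $\Psi$ smooth in $\Omega$. ∎

### 3.3. The lower bound for the pressure

From now on, $d\ge d_-:=\xi_2/(2C_1)$.

**Lemma 3.5.** *If $\epsilon$ is small, depending also on $K$, then an admissible solution has $P\ge P_w$ at every wall point where $\Theta^\flat=\Theta>\theta_1$.*

*Proof.* Suppose that $P<P_w$ at such a point $z_0$, with label $\xi_0\le\xi_1$. Then $p<p_2$ at $z_0$. By (2.8), $\Theta^\flat$ is nonincreasing beyond $\xi_0$ and equals $\Theta$ on $[\xi_0,\xi_2]$. So Lemma 3.1(d) gives $\theta=\Theta$ on $[\xi_0,\xi_2]$. For $0<\xi<\xi_0$, (2.9) gives $\theta\le\max(\Theta^\flat,\theta_*)\le\Theta$.

This has two consequences. First, near $z_0$ the wall lies on the fluid side of the translate of the profile that is tangent to it at $z_0$. By (1.4), $\Omega$ has an exterior disc of radius $c_K\xi_0$ at $z_0$.

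Second, put $Z=(\xi_0,0)$ and $R=c\xi_2$, with $c$ small. The disc $B_R(Z)$ misses the front and lies in $\{\xi<\xi_2\}$. In polar coordinates $(r,\varphi)$ about $Z$, the set $\Omega\cap B_R(Z)$ lies in the sector $\theta_*<\varphi<\pi$.

We use a cone barrier as in [16]. Fix $\nu$ with $1<\nu<\pi/(\pi-\theta_*)$, and put
$$
H=r^{1+\beta}\cos\Big(\nu\Big(\varphi-\frac{\pi+\theta_*}2\Big)\Big).
$$
Then $H\ge cr^{1+\beta}$ in the sector. For $\beta=0$, the Hessian of $H$ has one zero eigenvalue and one eigenvalue at most $-c/r$. The operator $\mathcal L$ is uniformly elliptic because $t\ge p_1/\Pi_w$. Hence $\mathcal LH<0$ for a small fixed $\beta>0$.

By (2.3) and (3.1), $\mathcal L\Psi\ge0$. Also $\Psi=0$ on the wall, and $\Psi\le Cy\le Cr$. The comparison principle gives
$$
\Psi\le CR^{-\beta}r^{1+\beta}\qquad\text{in }\Omega\cap B_R(Z). \tag{3.2}
$$
Thus $\Psi\le C\xi_0(\xi_0/\xi_2)^\beta$ within distance $\xi_0$ of $z_0$. The usual barrier on the exterior disc then gives
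$$
m(z_0)=|\nabla\Psi(z_0)|\le C_K(\xi_1/\xi_2)^\beta.
$$
By (2.7), the right side tends to $0$ with $\epsilon$. On the other hand, $\Pi=\Pi_N$ on the wall, so $m(z_0)\ge m(p_2/\Pi_N)>0$. This is a contradiction for small $\epsilon$. ∎

**Lemma 3.6.** *Let $\epsilon$ be as in Lemma 3.5, and let $\Phi$ be admissible. Let $r,\mu\ge0$, and suppose that $P\ge P_w-\mu$ on $\overline Q\cap\partial B_r(0)$. Let $\Delta$ be the total decrease of $\max(\Theta^\flat,\theta_w)$ on the part $a>r$ of the wall. Then*
$$
P\ge P_w-\mu-C\epsilon^{3/4}\Delta^{1/4}\qquad\text{in }Q\setminus B_r(0).
$$
*In particular, $p\ge p_w-C\epsilon^{3/4}$ in $Q$.*

*Proof.* Put $V=(P_w-\mu-P)_+$ in $Q\setminus B_r(0)$, and $V=0$ in the rest of the half-plane $\eta>0$. By Lemma 3.1(b), $V$ is continuous and vanishes on the shock, on the axis, and at infinity.

On $\{V>0\}$ we have $p<p_2$, so $\mathcal C$ is uniformly elliptic there. Replace $\mathcal C$ by the identity elsewhere. At wall points where $V>0$, (2.9) reads $\theta=\max(\Theta^\flat,\theta_w)$.

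Pass to the conformal coordinates $s+i\varphi=\log(a-d+i\eta)$, with $0<\varphi<\pi$. Define
$$
\omega(s)=\big(\partial_s\max(\Theta^\flat,\theta_w)\big)_-
$$
at wall points where $V>0$, and $\omega=0$ elsewhere. By (2.7), (2.8) and Lemma 3.5, $\omega\le2\epsilon$ almost everywhere. Also $\int\omega\,ds\le\Delta$. Hence $\|\omega\|_{L^4}\le C\epsilon^{3/4}\Delta^{1/4}$.

For a test function $\chi$ with compact support in $\{V>0\}$, which may be nonzero on the wall, (2.6) and Stokes' formula give
$$
\int\nabla\chi\cdot\mathcal C\nabla V=-\int d\chi\wedge d\theta=-\int_{\varphi=0}\chi\,\partial_s\theta\,ds.
$$
Take $\chi=\chi_0\min\{1,(V-\delta)_+/\delta\}$, where $\chi_0\ge0$ is smooth with compact support. Discard the nonnegative term in which the second factor is differentiated, and let $\delta\to0$. We obtain
$$
\int\nabla\chi_0\cdot\mathcal C\nabla V\le\int\chi_0(s,0)\,\omega(s)\,ds.
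$$

Extend $V$ by zero to $\varphi\ge\pi$, and reflect it evenly across $\varphi=0$. With the reflected coefficients,
$$
-\operatorname{div}(\mathcal C\nabla V)\le\partial_\varphi\big(\omega(s)\operatorname{sgn}\varphi\big)\qquad\text{in }\mathbb R^2.
$$
The function $V$ tends to $0$ as $s\to\pm\infty$, so it attains its maximum $V_0$. If $V_0>0$, apply the weak Harnack inequality [13, Theorem 8.18] to the nonnegative supersolution $V_0-V$ about a maximum point. This gives
$$
\int_{B_{8\pi}}(V_0-V)\le C\Big(\inf_{B_{4\pi}}(V_0-V)+\|\omega\|_{L^4}\Big)=C\|\omega\|_{L^4}.
$$
Since $V=0$ for $|\varphi|\ge\pi$, the left side is at least $cV_0$. This proves the first assertion.

For the second, take $r=\mu=0$, and use $p\ge P+k\vartheta(P)\ge p_w-(P_w-P)_+$. ∎

We now fix $\epsilon$ so that Lemma 3.5 holds and $p_w-C\epsilon^{3/4}>p_1$. Then every admissible solution with $d\ge d_-$ has $\min p>p_1$.

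## 4. Existence of the bow shock

### 4.1. Determination of the stand-off distance

Put $d_+=2C_2\xi_*$.

**Proposition 4.1.** *For every large $j$ there is $d\in[d_-,d_+]$ such that ⟦RP⟧, with $\tau=1$, has an admissible solution with $P(\infty)=P_w$.*

*Proof.* We follow a path of parameters indexed by $\lambda\in[0,2]$. For $\lambda\le1$, put $(\tau,d)=(\lambda,d_+)$. For $\lambda\ge1$, put $\tau=1$ and let $d$ decrease linearly from $d_+$ to $d_-$. Define
$$
\mathcal F(\Phi)=\min\{P(\infty)-P_w,\ \min p-p_1\},
$$
and let $\langle\cdot\rangle$ be the projection of $\mathbb R$ onto $[0,2]$.

*Step 1.* We find a solution of ⟦RP⟧ and a value $\lambda$ such that
$$
\lambda=\langle\lambda+\mathcal F(\Phi)\rangle. \tag{4.1}
$$
Work on the unit disc $\mathbb D$, with variable $\zeta$. The conformal change only conjugates $\mathcal C$ by rotations.

Extend $\Theta^\flat$ radially with a cut-off. Then $G=G(\zeta,P,\lambda)$ is continuous, and Lipschitz in $(\zeta,P)$ uniformly in $\lambda$. Let $G^\delta$ be its mollification in $(\zeta,P)$.

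Given $(\tilde\Phi,\tilde\lambda)\in C(\overline{\mathbb D})^2\times[0,2]$, evaluate at these data
$$
\mathcal E=\mathcal C+G^\delta_PJ,\qquad \mathbf g=\nabla_\zeta G^\delta.
$$
The matrix $\mathcal E$ is uniformly elliptic and $\mathbf g$ is bounded, independently of $\tilde\Phi,\tilde\lambda,\delta$. By Lax–Milgram there is a unique $\sigma\in W_0^{1,2}(\mathbb D)$ with
$$
\operatorname{div}\big(J^\top\mathcal E^{-1}J(\nabla\sigma+\mathbf g)\big)=0.
$$
By Meyers' theorem [15], $\|\nabla\sigma\|_{L^\varsigma}\le C_j\|\mathbf g\|_{L^\varsigma}$ for some $\varsigma>2$ depending only on the ellipticity constants.

The equation says that $\mathcal E^{-1}J(\nabla\sigma+\mathbf g)$ is curl free. So we may define $P$ by
$$
\nabla P=-\mathcal E^{-1}J(\nabla\sigma+\mathbf g),\qquad P=p_N\ \text{ at the foot}.
$$
Put
$$
\theta=\sigma+G^\delta(\zeta,P,\tilde\lambda),\qquad \lambda=\langle\tilde\lambda+\mathcal F(\tilde\Phi)\rangle.
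$$

The range of this map is bounded in $W^{1,\varsigma}(\mathbb D)^2\times[0,2]$, hence precompact. The map is also continuous. Indeed, uniform convergence of the data gives bounded pointwise convergence of the coefficients, and the linear problem has a unique solution. So Schauder's theorem gives a fixed point.

At a fixed point, $\nabla\theta=\nabla\sigma+\mathbf g+G^\delta_P\nabla P$. Therefore (2.6) holds, and $\theta=G^\delta$ on the boundary.

The bounds do not depend on $\delta$. Along a sequence $\delta\to0$, the fixed points converge uniformly and weakly in $W^{1,\varsigma}$. The limit satisfies (2.6), (2.9) and (4.1).

*Step 2.* Suppose $\lambda=0$. Then $\theta-\Lambda(P)$ vanishes on the whole boundary, where $\Lambda=\min(\vartheta,\ell)$. By (Q1), $\Phi$ is constant, so $\Phi=(p_N,0)$. Then $\mathcal F(\Phi)>0$, contrary to (4.1).

Hence $\lambda>0$, and (4.1) gives $\mathcal F(\Phi)\ge0$. So the solution is admissible. The first part of Lemma 3.3 excludes $\lambda=2$, and therefore $\mathcal F(\Phi)=0$.

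Since $\min p>p_1$, this means that $P(\infty)=P_w$. The second part of Lemma 3.3 now gives $d<d_+$. Hence $\lambda>1$ and $\tau=1$. ∎

### 4.2. Proof of Theorem 1.2

We let $j\to\infty$ in Proposition 4.1. Constants may now depend on the body, but not on $j$. The proof has five steps.

*Step 1: Compactness.* The walls are graphs $y=Y_j(\xi)$ with $0\le Y_j'\le1$. By Lemma 3.4, along a subsequence, $d_j\to d\in[d_-,d_+]$, the walls converge locally uniformly, and $f_j\to f$ and $h_j\to h$ in $C^\infty_{\rm loc}$. The distance bounds in that lemma show that the limiting front meets the limiting wall only at the foot. So the region $\Omega$ between them is connected.

Equation (2.3) is uniformly elliptic, and its right side and $\nabla\Psi_j$ are bounded. In two variables this gives interior $C^{1,\alpha}$ bounds [13, Theorem 12.4]. Schauder's estimates then give bounds of all orders. These also apply across the open axis, by reflection. Near the front we use Lemma 3.4.

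Hence a further subsequence converges smoothly on compact subsets of the union of $\Omega$, the front and the open axis. The limit satisfies (1.1), (1.2), $u,v\ge0$ and $t\ge p_1/\Pi_w$. By (3.1), the limit $\Psi$, like each $\Psi_j$, satisfies an equation
$$
\mathcal L\Psi=c_0(z)\Psi,\qquad 0\le c_0\le C. \tag{4.2}
$$
The function $\Psi$ is nonnegative, and positive on the front for $y>0$. By the strong maximum principle, $\Psi>0$ in $\Omega$.

*Step 2: The wall is the prescribed profile.* Fix $\xi'\in(0,\xi_2)$. Take a disc of small fixed radius with center on the line $x+y=3\xi'/4$. Move it along this line, from above, until it first touches the $j$-th wall. The point of contact $z_j$ has label in $[\xi'/2,\xi']$, and the disc does not meet the front.

By Step 1, $\Psi_j\ge c(\xi')>0$ on the concentric disc of half the radius, for large $j$. Hopf's barrier for (4.2) then gives $|\nabla\Psi_j(z_j)|\ge c'(\xi')>0$.

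At a wall point with $p=p^\sharp$, however, we have $|\nabla\Psi_j|=m(p^\sharp/\Pi_N)\to0$. So $p<p^\sharp$ at $z_j$ for large $j$. By Lemma 3.1(d), the inclination of the wall equals $\Theta$ on $[\xi',\xi_*]$. By Lemma 3.1(e), it equals $\Theta$ on $[\xi_*,j]$.

Since $\xi'$ is arbitrary and $Y_j(0)=0$, the limiting wall consists of the axis and the given profile.

*Step 3: Regularity at the body, and stagnation.* Krylov's boundary estimate [13, Theorem 9.31], combined with the interior estimate, shows that $\Psi$ is $C^{1,\alpha}$ up to the profile away from $O$. Since $\Psi=0$ there, the slip condition holds. Hopf's lemma for (4.2) gives $q>0$ on the profile and the axis, away from $O$.

In $\Omega$, the function $\Psi_y-\Psi_x=\hat\rho(u+v)$ is nonnegative and not identically zero. It solves the linear elliptic equation obtained by differentiating (2.3). By the strong maximum principle it is positive. Hence $q>0$ in $\Omega$.

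The proof of (3.2) applies to the limit with $Z=O$, and gives $\Psi\le C|z|^{1+\beta}$ near $O$. So the functions $\Psi(rz)/r$ tend to zero uniformly on the fluid part of $\{1\le|z|\le2\}$ as $r\to0$. They are bounded there in $C^{1,\alpha}$, because $|z|\kappa\le K$. By interpolation, $\nabla\Psi(z)\to0$ as $z\to O$. Thus $U$ is continuous at $O$, and $q(O)=0$.

*Step 4: The state at infinity.* We return to the solutions $\Phi_j$ on $Q$. Let $\delta>0$ be small. Below, $o(1)$ denotes quantities that tend to zero with $\delta$, uniformly in $j$.

Choose $r'>d_++\xi_*$ with $\Theta(r'-d_+)\le\theta_w+\delta$. On the wall $a\ge r'$, Lemma 3.1(e) gives $\theta_w\le\theta\le\theta_w+\delta$ and $P<P_*$. Since $\vartheta(P)\le\theta$, it follows that $P\le P_w+o(1)$ there.

By Lemma 3.2 there is $r''$, independent of $j$, such that $\Phi_j$ has oscillation at most $\delta$ on some quarter circle about the foot with radius in $(r',r'')$. At the shock endpoint, $P\ge P_w$. So the states on the whole arc are within $o(1)$ of $(P_w,\theta_w)$. By monotonicity, so are the shock states beyond the arc.

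Openness now gives $|\theta-\theta_w|=o(1)$ and $P\le P_w+o(1)$ outside the arc. Lemma 3.6, with $\mu=o(1)$ and $\Delta\le\delta$, gives $P\ge P_w-o(1)$ there.

Finally, $|z|\le\xi+2d_j\le C(a+\eta)+2d_+$. So these bounds hold for large $|z|$, uniformly in $j$, and they pass to the limit. This proves condition 4 of ⟦BSP⟧.

*Step 5: The front.* In the limit, $\theta\ge\vartheta(P)$, with equality on the front. The map $(P,\theta)$ is locally quasiregular up to the front. It is nonconstant on the connected region $\Omega$, hence on every open subset. By (Q2), $P$ is strictly monotone along the front for $y>0$. So $f'=F(P)$ is strictly increasing.

Reflection in the axis gives the required solution, and $d\in[d_-,d_+]$ gives (1.5). ∎

## 5. Necessity of a curvature condition

*Proof of Theorem 1.3.* Let $\Omega$ be the upper half of $\mathcal D_+$. The proof has three steps.

*Step 1.* Since $u+v>0$ in $\Omega$, each streamline traced backward reaches the front. Hence $B$ is constant and $\Pi_N\le\Pi\le\Pi_s$, where $\Pi_s$ is the stagnation pressure at the sonic point of the polar. At $O$ we have $p=\Pi_N$.

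As in Lemma 3.4, $|\nabla\Psi|\le C$, and $\Psi\ge cy$ on the front. On the profile, $y\ge|z|\sin\theta_w$. It follows that a point $z$ of the profile is at distance at least $c|z|$ from the front and from the axis.

*Step 2.* Remove from $\Omega$ a small disc about $O$ on which $p>p_2$. On the rest, the map $(p,\theta)$ is nonconstant, locally quasiregular, and continuous up to the boundary, including infinity.

Consider a point $(p_0,\theta_0)$ with $p_0<p_2$ and $\theta_0>0$. For almost every such point, the winding number is the signed number of crossings of the ray $\{p<p_0,\ \theta=\theta_0\}$. The contributions are as follows.

- The axis and the small circle do not meet the ray.
- The profile contributes $0$ or $1$. It contributes $0$ if $\theta_0<\theta_w$.
- The image of the front is homotopic within the polar to the arc from $p_w$ to $p_N$. This arc contributes $-1$ if the ray meets its weak part, and $+1$ if the ray meets its strong part.

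So the winding number is at most $2$. Inside the polar, where $\theta_0<\vartheta_0(p_0)$, it is at most $0$. By openness and continuity, no state lies inside the polar. In particular, $p\ne p_*$ on the connected part of the profile where $\Theta<\theta_*$. Since $p\to p_w$, we have $p<p_*$ on that part.

*Step 3.* By (2.2), the Jacobian of $(p,\theta)$ is at least $\rho q^2|\nabla\theta|^2$. It is also at least $(1-M^2)|\nabla p|^2/(\rho q^2)$.

By Step 1, $c\le\rho q^2\le C$ on $\{p<p_2\}$, and $1-M^2\ge c$ on $\{p>p_N\}$. The bound on the winding number and the area formula therefore give
$$
\int_{\{p<p_2\}}|\nabla\theta|^2+\int_{\{p_N<p<p_2\}}|\nabla p|^2\le C. \tag{5.1}
$$

Put $\delta=\Theta(z)-\Theta(z')$. We may assume that $|z-z'|<c|z|$. For $|z-z'|<r<c|z|$, the circle $\partial B_r(z)$ meets $\Omega$ in one arc, with both endpoints on the profile. The flow angles at the endpoints differ by at least $\delta$, and $p<p_*$ at the downstream endpoint.

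Either this arc stays in $\{p<p_2\}$, or $p$ runs through the whole interval $(p_N,p_2)$ on it. By Cauchy–Schwarz, the left side of (5.1) is at least
$$
c\,\min(\delta,\ p_2-p_N)^2\,\log\frac{c|z|}{|z-z'|}.
$$
Since $\delta\le\pi/2$, this proves (1.6). ∎
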